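\documentclass[11pt]{amsart}
\usepackage{parskip,geometry,amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks

\newcommand\R{\mathbb{R}}
\newcommand\BC{\mathbf{C}}
\newcommand\E{\mathcal{E}}
\newcommand\CN{\mathcal{N}}
\newcommand\Leb{\mathcal{L}^n}
\newcommand\mm{\mathbf{m}}
\newcommand\mt{\widetilde{\mathbf{m}}}
\newcommand\dd{\mathbf{d}}
\newcommand\qq{\mathbf{q}}
\newcommand\sss{\mathbf{s}}
\newcommand\spt{\textnormal{spt}}
\newcommand\dist{\textnormal{dist}}
\newcommand\Lip{\textnormal{Lip}}
\newcommand\ext{\,\mathrm{d}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\renewcommand\div{\textnormal{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stationary Varifolds near Hyperplanes of Multiplicity Two]{Uniqueness of Tangent Cones for Stationary Codimension One Integral Varifolds near Hyperplanes of Multiplicity Two}
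\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if one tangent cone to a stationary integral $n$-varifold in $\R^{n+1}$ is a hyperplane of multiplicity two, then it is the only tangent cone at that point. There is no stability assumption, no restriction on classical singularities or topology, and no exceptional set. More generally, when the varifold is close to such a hyperplane, every point of density $\geq 2$ has density exactly $2$ and a unique tangent cone, which is a sum of two hyperplanes and is approached at a uniform logarithmic rate. The proof rests on a one-sided \L ojasiewicz inequality, and on a strict signed excess inequality which detects the necks joining the two sheets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Result}\label{sec:intro}

Allard's theorem (\cite{All}) describes a stationary integral varifold completely near a point where some tangent cone is a plane of multiplicity one. At a branch point the plane has higher multiplicity, and the first question is whether it is the only tangent cone. Small catenoids show that closeness to a multiplicity two plane does not force a varifold to be a two-valued graph. Thus neither Allard's argument nor L.~Simon's uniqueness theorems for multiplicity one cones (\cite{Sim83, Sim93}) apply.

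In codimension one, much is known when the regular part is stable. N.~Wickramasekera (\cite{Wic}), extending the work of R.~Schoen and L.~Simon (\cite{SS}), showed that branch points do not occur in the absence of classical singularities. P.~Minter and Wickramasekera (\cite{MW}) studied the class $\mathcal{S}_Q$ of stable varifolds with no classical singularities of density $<Q$. They proved a multi-valued regularity theorem, and hence uniqueness of the tangent cone, at branch points of density $Q$. Minter (\cite{Min}) then treated classical cones of density $Q+1/2$ in $\mathcal{S}_Q$, as a step towards branch points which may be surrounded by classical singularities of lower density. Already at density $2$, these results need both stability and the absence of triple junctions. The role of the two hypotheses is to make the sheets separate in any region where the density drops.

For varifolds which are only stationary, S.~Becker-Kahn, Minter and Wickramasekera (\cite{BMW}) proved a regularity theorem near multiplicity two planes, in any codimension, by taking this separation property as a hypothesis. B.~Krummel, Minter and Wickramasekera (\cite{KMW}) bounded the dimension of the branch set in classes where such a regularity theorem holds. Two recent preprints of OpenAI (\cite{OA1, OA2}) show that the singular set of any stationary integral $n$-varifold is $\mathcal{H}^n$-null, and indeed has dimension at most $n-1$. These last results concern the size of the singular set rather than the behaviour at a given singular point. The separation property should not be expected in general: for smooth ambient metrics, C.~De~Lellis, J.~Hirsch, Z.~Lihn and L.~Spolaor (\cite{DHLS}) have constructed minimal hypersurfaces with infinitely many necks accumulating at a density $2$ branch point.

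In the present work we prove uniqueness at every density $2$ branch point in codimension one, assuming only stationarity. Necks, triple junctions and density gaps are all permitted, at every scale. Throughout, $n\geq 2$ and $\eta_{Z,\rho}(X):=(X-Z)/\rho$. Our main result is the following.

\begin{thmx}\label{thm:A}
There are $\eps,\alpha\in(0,1)$ and $C<\infty$, depending only on $n$, with the following property. Let $V$ be a stationary integral $n$-varifold in $B_2^{n+1}(0)$ with
$$(\omega_n2^n)^{-1}\|V\|(B^{n+1}_2(0))<5/2\qquad\text{and}\qquad \int_{B^{n+1}_2(0)}|x^{n+1}|^2\ext\|V\|<\eps.$$
Then for all $Z,Z'\in B^{n+1}_1(0)\cap\{\Theta_V\geq 2\}$:
\begin{enumerate}
\item[(i)] $\Theta_V(Z)=2$, and $V$ has a unique tangent cone $\BC_Z$ at $Z$, which is the sum of two (possibly equal) hyperplanes;
\item[(ii)] for every $\rho\in(0,1/2]$,
$$\dist_{\mathcal H}\big(\spt\|(\eta_{Z,\rho})_\#V\|\cap B^{n+1}_1(0),\,\spt\|\BC_Z\|\cap B^{n+1}_1(0)\big)\leq C|\log\rho|^{-\alpha};$$
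\item[(iii)] if $0<|Z-Z'|\leq 1/2$, then
$$\dist_{\mathcal H}\big(\spt\|\BC_Z\|\cap B^{n+1}_1(0),\,\spt\|\BC_{Z'}\|\cap B^{n+1}_1(0)\big)\leq C\big|\log|Z-Z'|\big|^{-\alpha}.$$
\end{enumerate}
\end{thmx}

Theorem \ref{thm:A} has the following consequences for branch points and for minimal hypersurfaces of the sphere.

\begin{thmx}\label{thm:B}
\textnormal{(i)} Let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$. If one tangent cone to $V$ at $Z$ is $2|P|$, for a hyperplane $P$, then it is the unique tangent cone at $Z$. Moreover, every $X\in\spt\|V\|\setminus\{Z\}$ sufficiently close to $Z$ obeys $\Theta_V(X)\leq2$ and
$$\dist(X-Z,P)\leq C|X-Z|\,\big|\log|X-Z|\big|^{-\alpha}.$$

\textnormal{(ii)} Every stationary integral $(n-1)$-varifold in the round sphere $S^n$ which is sufficiently close, as a varifold, to an equator of multiplicity two has mass at most $2\mathcal H^{n-1}(S^{n-1})$. Equality holds only for a sum of two equators.
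\end{thmx}

\textbf{Remark:} N.~Kapouleas (\cite{Kap}; see also \cite{KM}) constructed embedded minimal surfaces in $S^3$ converging to a multiplicity two equator. Theorem \ref{thm:B}(ii) bounds the area of all such doublings, in every dimension, without symmetry or smoothness assumptions. These examples also explain the main difficulty in Theorem \ref{thm:A}. The cones over them are arbitrarily flat, their excess does not decay, and their blow-ups need not be pairs of linear functions. They must be excluded by showing that their density is below $2$, although the deficit can be negligible compared with the square of the excess. \hfill$\blacktriangle$

\textbf{Remark:} We do not treat higher multiplicity or higher codimension. In both cases the classification in Lemma \ref{lemma:class} fails for the linear problem, as the multi-valued functions $\textnormal{Re}\,\zeta^{1/3}$ and $\zeta^{1/2}$ of $\zeta\in\mathbb{C}$ show. We also make no claim that the rate in Theorem \ref{thm:A} is optimal. \hfill$\blacktriangle$

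The density deficit is detected by the next estimate. Here $g:=|\nabla^Vx^{n+1}|^2$ is the square of the tilt, and \emph{flat} means that $V$ has small tilt excess and mass ratio near $2$ (Definition \ref{defn:flat}).

\begin{thmx}\label{thm:C}
There are $c,\gamma>0$ and $C<\infty$, depending only on $n$, such that if $V$ is flat in $B_4^n(0)\times\R$, and $\phi=\phi(x^1,\dotsc,x^n)\geq0$ vanishes outside $B^n_1(0)$ and has $\Lip(\phi)\leq1$, then
$$\int\phi\ext\|V\|-2\int_{\R^n}\phi\;\leq\;\frac12\int\phi g\ext\|V\|-c\int\phi g^2\ext\|V\|+C\Big(\int_{B^n_4(0)\times\R}g\ext\|V\|\Big)^{1+\gamma}.$$
\end{thmx}

The closest earlier result is the signed excess theorem of \cite{OA1}. That theorem holds for all multiplicities and codimensions, has no negative quartic term, and gains a factor which is smaller than every negative power of the logarithm of the excess. It is proved by selecting centres through the contact set of a heat potential and then using a packing argument. Section \ref{sec:signed} follows the same broad scheme, for which credit is due to \cite{OA1}. The negative term and the power gain are the new features here, and we need both. We use no result of \cite{OA1, OA2}.

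\subsection{Overview of Paper}
Section \ref{sec:prelim} collects the approximation results we need. Section \ref{sec:radial} derives a monotonicity formula in the style of Almgren and Weiss (\cite{Alm, Wei}), in which the signed excess appears explicitly. Section \ref{sec:blow-up} classifies blow-ups of sequences for which $\int g^2$ is a power smaller than $\int g$. Section \ref{sec:signed} proves Theorem \ref{thm:C}, in a slightly stronger form. Section \ref{sec:loj} proves the \L ojasiewicz inequality, and Section \ref{sec:proof} iterates it in the manner of \cite{Sim83}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation and Definitions}
We use the monotonicity formula, the constancy theorem, and Allard's compactness and regularity theorems freely (see \cite{SimGMT}). Constants $c,C$ depend only on $n$ unless we say otherwise, and $A\lesssim B$ means $A\leq CB$. Along sequences we often drop the index, and we pass to subsequences without comment.

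Write $X=(x,z)\in\R^n\times\R$ and $\pi(X)=x$. Open balls in $\R^n$ and $\R^{n+1}$ are $B_r(y)$ and $B^{n+1}_r(Y)$, and $C_r(y):=B_r(y)\times\R$. The centre is omitted when it is $0$. For a varifold $V$ put $\mu:=\|V\|$. Let $T_X$ be the tangent hyperplane, $\nu=(\nu',\nu_{n+1})$ a unit normal, $\nabla$ the tangential gradient, and $X^\perp:=(X\cdot\nu)\nu$. Thus $g=|\nabla z|^2=|\nu'|^2$. Suprema and oscillations over subsets of $\R^{n+1}$ are taken on $\spt\,\mu$. The distance $|P-P'|$ between hyperplanes is the sine of their angle. We use the following measures on $\R^n$:
$$\mm:=\pi_\#\mu,\qquad \mt:=\mm-2\Leb,\qquad \dd:=\pi_\#(g\mu),\qquad \qq:=\pi_\#(g^2\mu),\qquad \sss:=\mt-\tfrac12\dd.$$
We call $\sss$ the \emph{signed excess}. For a measure $\sigma$ we write $(\sigma)_{y,r}:=\sigma(B_r(y))/|B_r|$.

If $V$ is stationary with finite mass in a cylinder, its support is bounded over compact subsets of the base. For $Y\in C^1_c(\R^n;\R^n)$ and Lipschitz $\Phi(x,z)$, both supported over a compact subset of the base, we have
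\begin{equation}\label{E:fv}
\int\div\,Y\ext\mt=\int\nu'\cdot DY\nu'\ext\mu,\qquad \int\nabla z\cdot\nabla\Phi\ext\mu=0.
\end{equation}
The mean value and Caccioppoli inequalities give, for $t\in(0,1)$ and $z_0\in\R$,
\begin{equation}\label{E:sup}
\sup_{C_{tr}}|z-z_0|^2+r^{2-n}\dd(B_{tr})\leq C(n,t)\,r^{-n}\int_{C_r}|z-z_0|^2\ext\mu,
\end{equation}
and likewise in balls.

\subsection{Known Approximation Results}
The constant $\eps_0=\eps_0(n)>0$ below is chosen so small that Lemma \ref{lemma:known} holds.

\begin{defn}\label{defn:flat}
We say $V$ is \emph{flat} in $C_r(y)$ if it is a stationary integral $n$-varifold there, with $(\dd)_{y,r}\leq\eps_0$, $(\mm)_{y,r}\leq9/4$ and $(\mm)_{y,r/2}\geq7/4$.
\end{defn}

\begin{lemma}\label{lemma:known}
Let $V$ be flat in $C_r$ and set $\Lambda:=(\dd)_{0,r}$.
\begin{enumerate}
\item[(i)] If $B_\rho(x)\subset B_{7r/8}$ and $\rho\geq r/100$, then $|(\mm)_{x,\rho}-2|<1/4$.
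\item[(ii)] Either $\textnormal{osc}_{C_{3r/4}}z\lesssim r\Lambda^{1/2n}$, or $V$ \emph{splits}: in $C_{3r/4}$ it is the sum of two disjoint smooth minimal graphs with slopes $\lesssim\sqrt\Lambda$.
\item[(iii)] Let $M(x):=\sup_{\rho\leq r/4}(\dd)_{x,\rho}$ and $\Sigma:=\{x\in B_{r/2}:M(x)>\eps_0\}$. There are functions $f_1\leq f_2$ on $B_{r/2}$, with $\Lip(f_i)\leq1$ and values between $\inf_{C_{r/2}}z$ and $\sup_{C_{r/2}}z$, such that over $B_{r/2}\setminus\Sigma$ the varifold $V$ is the sum of their graphs, and its support is their union.
\end{enumerate}
\end{lemma}

These facts go back to Almgren (\cite{Alm}) and U.~Menne (\cite{Men}); we take them from \cite{BDD}. Part (i) is \cite[Lemma 2.3]{BDD}. By \cite[Theorem 1.9]{BDD}, the support in $C_{7r/8}$ lies in two horizontal slabs of width $\lesssim r\Lambda^{1/2n}$. If these are disjoint and both meet the support in $C_{3r/4}$, Allard's theorem applies in each, which gives (ii). Part (iii) is \cite[Theorem 1.11]{BDD}, applied in finitely many smaller cylinders and followed by Lipschitz extension.

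Iterating (i) shows that if $x\in B_{r/2}$ and $(\dd)_{x,t}\leq\eps_0$ for all $t\in[\rho,r/4]$, then $V$ is flat in $C_\rho(x)$. We use this repeatedly. We also have
\begin{equation}\label{E:bad}
|\Sigma|+\mm(\Sigma)+|\sss|(B_{r/2})+\int_{B_{r/2}}|Df|^4\lesssim\qq(B_r),\qquad |\mt|(B_{r/2})+\int_{B_{r/2}}|Df|^2\lesssim\dd(B_r).
\end{equation}
To see this, note that $\dd(B)^2\leq\mm(B)\qq(B)$ for every ball $B$, so we may assume $\Lambda$ is much smaller than $\eps_0$. About each $x\in\Sigma$ take the largest ball $B$ with $\dd(B)=\eps_0|B|$. Then $|5B|+\mm(5B)\lesssim|B|\lesssim\qq(B)$, and Vitali's lemma bounds $|\Sigma|+\mm(\Sigma)$. Off $\Sigma$ the area formula gives
\begin{equation}\label{E:s0}
\sss=\pi_\#(s_0(g)\mu),\qquad s_0(g):=1-\tfrac g2-\sqrt{1-g}\in[0,g^2],
\end{equation}
and the rest of \eqref{E:bad} follows.

We always write $w:=(f_1+f_2)/2$ and $u:=(f_2-f_1)/2\geq0$. Let $\bar w,\bar u$ be their averages over $B_{r/2}$. For small $\Lambda$, part (ii), \eqref{E:sup}, \eqref{E:bad} and the Poincar\'e inequality give
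\begin{equation}\label{E:height}
\sup_{C_{3r/8}}|z-\bar w|\lesssim\bar u+r\sqrt\Lambda.
\end{equation}
If $\Phi$ is Lipschitz and supported over a compact subset of $B_{r/2}$, and $\Phi_i(x):=\Phi(x,f_i(x))$, then \eqref{E:fv} and \eqref{E:bad} give
\begin{equation}\label{E:outer}
\Big|\sum_i\int Df_i\cdot D\Phi_i\Big|\lesssim\sum_i\int|Df_i|^3|D\Phi_i|+\Lip(\Phi)\,\qq(B_r).
\end{equation}

\subsection{Blow-Ups Relative to a Hyperplane of Multiplicity Two}
Let $\Omega$ be a ball or $\R^n$. Suppose stationary integral varifolds $V_j$ converge to $2|\Omega\times\{0\}|$, and that $|z|\leq C(K)E_j$ on their supports over each compact $K\subset\Omega$, where $E_j\to0$. By \eqref{E:sup} and \eqref{E:bad}, a subsequence of $(w_j,u_j)/E_j$ converges, locally in $L^2$ and weakly in $W^{1,2}$, to a pair $(w,u)$. We call this pair a \emph{blow-up}. It does not depend on the local choice of the functions $f_i$. We may also assume $\dd_j/E_j^2\rightharpoonup\hat\dd$. Taking $\Phi=\zeta(x)$ and $\Phi=z\zeta(x)$ in \eqref{E:fv} gives
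\begin{equation}\label{E:blow}
\Delta w=0,\qquad\Delta(w^2+u^2)=\hat\dd\geq2|Dw|^2+2|Du|^2.
\end{equation}
In particular $u^2$ is subharmonic, and we take its upper semicontinuous representative.

\begin{defn}
A blow-up is \emph{neck-free} if there is $\theta>0$ such that $\qq_j(K)\leq E_j^{2+\theta}$ for each compact $K\subset\Omega$ and all large $j$.
\end{defn}

\section{Radial Identities}\label{sec:radial}

Let $V$ be stationary and integral, with finite mass, in $C_R$. Put $\varrho:=|x|$ and $\nu_\varrho:=\nu'\cdot x/|x|$. Covering a thin cylinder by balls and using the monotonicity formula gives $\mm(B_r)=O(r^{n-1})$ as $r\to0$. Hence the following are finite for $r<R$:
$$P(r):=\int_{C_r}\varrho^{2-n}\nu_\varrho^2\ext\mu,\qquad S(r):=\int_0^r\rho^{1-n}\sss(B_\rho)\ext\rho,$$
$$H(r):=r^{-n}\Big(\int_{C_r}z^2(n-g)\ext\mu+2\int_0^r\rho\,\dd(B_\rho)\ext\rho\Big).$$
By \eqref{E:sup}, $\sup_{C_{r/2}}z^2\lesssim H(r)$. Given $r_0\in(0,R)$ and $U_0\geq H(r_0)$, define for $r\geq r_0$
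$$U(r):=U_0+2\int_{r_0}^r\rho^{1-n}\dd(B_\rho)\ext\rho,\qquad Z(r):=n\int_{C_r\setminus C_{r_0}}\varrho^{-n}z^2\nu_\varrho^2\ext\mu.$$
A dot denotes $r\,\mathrm d/\mathrm dr$, so $\dot U=2r^{2-n}\dd(B_r)$.

\begin{lemma}\label{lemma:radial}
For $\beta\in\R$ and any bounded Borel function $k=k(r)$ we have, as measures on $(0,R)$,
\begin{align}
\mathrm d\big(r^{\beta-n}\mt(B_r)\big)&=r^{\beta-2}\ext P+r^{\beta-n-1}\big(\beta\mt(B_r)-\dd(B_r)\big)\ext r,\label{E:beta}\\
\mathrm dP&\geq\big(kr^{2-n}\dd(B_r)-\tfrac14k^2H\big)\ext r/r.\label{E:CS}
\end{align}
Moreover,
\begin{equation}\label{E:PS}
r^{2-n}\mt(B_r)=P+2S,\qquad\text{and}\qquad H\leq U+Z\ \text{ on }[r_0,R).
\end{equation}
Finally, let $\lambda\in(0,1)$ and $F:=P+\lambda S-\frac\lambda4U$. For every Borel function $\epsilon:[r_0,r]\to[0,1]$,
\begin{equation}\label{E:weiss}
\frac{F(r)}{r^\lambda}-\frac{F(r_0)}{r_0^\lambda}\geq\int_{r_0}^r\Big[\frac{\epsilon\lambda}2(\dot U-\lambda U)-\frac{\epsilon^2\lambda^2}4U+\lambda(2-\lambda)S-\lambda^2Z\Big]\frac{\mathrm d\rho}{\rho^{1+\lambda}}.
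\end{equation}
\end{lemma}

\begin{proof}
Let $\chi=\chi(\varrho)$ be a cut-off function. Taking $Y=\chi x$ in \eqref{E:fv} gives \eqref{E:beta}. Integrating with $\beta=2$ gives the first part of \eqref{E:PS}. The test function $\Phi=z\chi$ and the vector field $z^2\chi\,(x,0)$ give, in turn,
$$\varrho_\#\big(z\nabla z\cdot\nabla\varrho\,\mu\big)=\dd(B_r)\ext r,\qquad \varrho_\#\big(z^2|\nabla\varrho|^2\mu\big)=r^{n-1}H\ext r.$$
Since $|\nabla z\cdot\nabla\varrho|=|\nu_{n+1}\nu_\varrho|\leq|\nabla\varrho||\nu_\varrho|$, we have $kz\nabla z\cdot\nabla\varrho\leq\varrho\nu_\varrho^2+k^2z^2|\nabla\varrho|^2/(4\varrho)$. This yields \eqref{E:CS}. Differentiating $r^nH$ and using $|\nabla\varrho|^2=1-\nu_\varrho^2$ gives
$$r^n\ext H=2r\,\dd(B_r)\ext r+\varrho_\#\big(z^2(n\nu_\varrho^2-g)\mu\big),$$
so $H\leq U+Z$.

By the definition of $\sss$ we have $\dot S=P+2S-\dot U/4$. Apply \eqref{E:CS} with $k=\lambda(1+\epsilon)$ and use $H\leq U+Z$. The result is that $\dot F-\lambda F$ is at least the expression in square brackets in \eqref{E:weiss}.
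\end{proof}

\section{Classification of Neck-Free Blow-Ups}\label{sec:blow-up}

In the next two lemmas, $V_j$ is flat in $C_8$, $\dd_j(B_8)\leq\Lambda_j\to0$, and $\qq_j(B_8)=o(\Lambda_j)$. We write $h_j$ for the average of $u_j$ over $B_4$.

\begin{lemma}\label{lemma:sep}
\textnormal{(a)} A subsequence of $(w_j-\bar w_j)/\sqrt{\Lambda_j}$ converges strongly in $W^{1,2}_{\textnormal{loc}}(B_4)$ to a harmonic function.

\textnormal{(b)} Suppose $\liminf h_j/\sqrt{\Lambda_j}>0$, and that for some $\sigma_j\in(0,h_j/2]$,
$$\frac{h_j}{\sigma_j}\Big(\qq_j(B_8)+\int_{B_2\cap\{u_j<\sigma_j\}}|Du_j|^2\Big)=o(\Lambda_j).$$
Then a subsequence of $(u_j-h_j)/\sqrt{\Lambda_j}$ converges strongly in $W^{1,2}_{\textnormal{loc}}(B_2)$ to a harmonic function.
\end{lemma}

\begin{proof}
By \eqref{E:bad} and H\"older's inequality, $\int|Df|^3=o(\Lambda)$. Let $\zeta$ be a test function. Using \eqref{E:outer} with $\Phi=\sqrt\Lambda\,\zeta$ shows that the weak limit in (a) is harmonic. Using $\Phi=\zeta(w-\bar w)$ then shows that the energies converge.

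Part (b) follows from elliptic estimates if $V$ splits, so assume $h\lesssim1$. By \eqref{E:height}, $u\leq C_1h$ on $B_3\setminus\Sigma$, with $C_1$ independent of $j$. For $\zeta\in C^1_c(B_2)$ let $\phi$ be either $h\zeta$ or $\zeta\min\{u-h,C_1h\}$. Let $\chi(s):=\max\{-1,\min\{s,1\}\}$. Applying \eqref{E:outer} to $\Phi=\phi\,\chi((z-w)/\sigma)$ gives
$$\int Du\cdot D\big(\phi\chi(u/\sigma)\big)=O\Big(\int|Df|^3+\frac h\sigma\qq(B_8)\Big)=o(\Lambda).$$
Replacing $\chi(u/\sigma)$ by $1$ changes the left side by at most a constant times
$$\frac h\sigma\int_{B_2\cap\{u<\sigma\}}|Du|^2+h\int_{B_2\cap\{u<\sigma\}}|Du|.$$
This is $o(\Lambda)$, since $|\{u<\sigma\}|\lesssim\Lambda/h^2$ by the Poincar\'e inequality. So $\int Du\cdot D\phi=o(\Lambda)$. The first choice of $\phi$ shows that the weak limit is harmonic. The second shows that the energies converge, as the truncation only acts on $\Sigma$.
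\end{proof}

\begin{lemma}\label{lemma:split}
For $\theta\in(0,1)$ there is $A=A(n,\theta)$ such that the conclusion of Lemma \ref{lemma:sep}\textnormal{(b)} holds whenever $\qq_j(B_8)\leq\Lambda_j^{1+\theta}$ and $h_j\geq A\sqrt{\Lambda_j}$.
\end{lemma}

\begin{proof}
We may assume $V$ does not split, so $h\lesssim\Lambda^{1/2n}$. Set $\vartheta:=\Lambda^{\theta/2}$ and $\sigma:=h\Lambda^{\theta/4}$. Let $G$ be the set of $y\in B_2\setminus\Sigma$ such that $(\qq+|\sss|)(B_\rho(y))\leq\vartheta\,\dd(B_\rho(y))$ for all $\rho\leq1$. By \eqref{E:bad} and Besicovitch's theorem, $\int_{B_2\setminus G}|Du|^2\lesssim\Lambda^{1+\theta/2}$. By Lemma \ref{lemma:sep} it therefore suffices to show that $u\geq\sigma$ on $G$.

Suppose $y\in G$ and $u(y)<\sigma$, and move $(y,f_1(y))$ to the origin. The inequality $\dd(B)^2\leq\mm(B)\qq(B)$ gives $(\dd)_{0,\rho}\leq3\vartheta$ for $\rho\leq1$. In either case of Lemma \ref{lemma:known}(ii), it follows that $|z|\leq2\sigma+C\rho\vartheta^{1/2n}$ in $C_\rho$ for $\rho\leq1/2$.

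Apply Section \ref{sec:radial} with $r_0:=\sigma\vartheta^{-1/2n}$, noting that $\Lambda\leq r_0\to0$. We can take $U_0=C\sigma^2$ so large that $U_0\geq H(r_0)+2\int_0^{r_0}\rho^{1-n}\dd(B_\rho)\ext\rho$. Then $|S|\leq\vartheta U$ and $Z\lesssim\vartheta^{1/n}P$ on $[r_0,1/2]$.

Put $U_1:=U(1/2)$. By \eqref{E:PS} and \eqref{E:bad}, $P(1/2)\leq C\Lambda+2\vartheta U_1$. For large $A$, the Poincar\'e inequality gives $H(1/2)\gtrsim\int_{B_{1/2}\setminus\Sigma}u^2\gtrsim h^2$. Hence $U_1\gtrsim h^2\geq A^2\Lambda$. With $\lambda:=\theta/4n$ and $A$ large, we obtain $F(1/2)\leq-\lambda U_1/8$. Now \eqref{E:weiss} with $\epsilon=0$ gives
$$-r_0^{-\lambda}U_0\leq r_0^{-\lambda}F(r_0)\leq-\tfrac\lambda8U_1+C\vartheta^{1/n}r_0^{-\lambda}U_1.$$
Since $\vartheta^{1/n}r_0^{-\lambda}\leq\Lambda^{\theta/4n}\to0$, we get $\lambda h^2\lesssim\Lambda^{-\lambda}\sigma^2=\Lambda^{\theta/2-\lambda}h^2$. This is false for large $j$.
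\end{proof}

We can now describe the neck-free blow-ups. Parts (b) and (c) below use Almgren's frequency function and Federer's dimension reduction, much as in the study of segregated harmonic functions (see \cite{TT}).

\begin{lemma}\label{lemma:class}
Let $(w,u)$ be a neck-free blow-up.
\begin{enumerate}
\item[(a)] The function $u$ is continuous, and is harmonic in $\{u>0\}$. The convergence to $(w,u)$ is strong in $W^{1,2}_{\textnormal{loc}}$.
\item[(b)] If $u\not\equiv0$, then $N(y,\rho):=\rho\int_{B_\rho(y)}|Du|^2\big/\int_{\partial B_\rho(y)}u^2$ is non-decreasing in $\rho$. It is at least $1$ whenever $u(y)=0$.
\item[(c)] If $u$ is homogeneous of degree one about the centre of $\Omega$ (or about some point, when $\Omega=\R^n$), then $u$ is the absolute value of an affine function.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescaling and applying Lemma \ref{lemma:split} shows that $u$ is harmonic near $y$ provided
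\begin{equation}\label{E:crit}
\rho^{2-n}\hat\dd(B_{9\rho}(y))+\rho^2=o\Big(\Big(\rho^{-n}\int_{B_{4\rho}(y)}u\Big)^2\Big)\qquad\text{as }\rho\to0.
\end{equation}

(a) As $w^2+u^2$ is locally bounded, \eqref{E:blow} gives $\int_0^{\rho_0}\rho^{1-n}\hat\dd(B_\rho(y))\ext\rho<\infty$ for small $\rho_0$. So the left side of \eqref{E:crit} tends to $0$. The averages of $u$ tend to $u(y)$, because $u^2$ is subharmonic. Thus \eqref{E:crit} holds whenever $u(y)>0$. Hence $\{u>0\}$ is open and $u$ is harmonic there. Upper semicontinuity gives continuity at the zeros.

Testing with $\zeta(u-t)_+$ and letting $t\downarrow0$ gives $\Delta(u^2)=2|Du|^2$. So equality holds in \eqref{E:blow}, and the convergence is strong.

(b) By \eqref{E:bad}, $\sss_j=o(E_j^2)$ locally. We may thus pass to the limit in the first identity of \eqref{E:fv}. Subtracting the corresponding identity for the harmonic function $w$ leaves
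\begin{equation}\label{E:squeeze}
\int|Du|^2\div\,Y-2Du\cdot DY\,Du=0.
\end{equation}
Together with $\Delta(u^2)=2|Du|^2$, this gives the usual properties of the frequency (see \cite[Section 3.4]{DS}). Namely, $u$ vanishes on no ball, $N(y,\cdot)$ is non-decreasing, it is constant exactly when $u$ is homogeneous about $y$, and $2N$ is the derivative of $\log\big(\rho^{1-n}\int_{\partial B_\rho(y)}u^2\big)$ with respect to $\log\rho$.

Let $u(y)=0$ and $N_0:=N(y,0^+)$. If $N_0=0$, then the Poincar\'e inequality gives \eqref{E:crit}. So $u$ is harmonic near $y$, and vanishes near $y$ by the minimum principle, which is impossible.

Suppose $0<N_0<1$. A subsequence of the normalised rescalings of $u$ at $y$ converges to a non-zero function $v$ on $\R^n$. With the same normalisation $w-w(y)$ tends to $0$, because $N_0<1$. By \eqref{E:sup} and a diagonal argument, $(0,v)$ is a neck-free blow-up, with $\theta/2$ in place of $\theta$. Its spherical $L^2$ means are a multiple of $\rho^{N_0}$, so $v$ is homogeneous of degree $N_0$.

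Among all non-zero homogeneous $v$ of degree in $(0,1)$ for which $(0,v)$ is a neck-free blow-up, choose one whose subspace $L$ of translation invariance has maximal dimension. At any zero of $v$ the frequency is positive and at most the degree. Rescaling at a zero outside $L$ would enlarge $L$. So $v$ is positive and harmonic off $L$. If $\dim L\leq n-2$, then $L$ is removable, contradicting the minimum principle. If $\dim L=n-1$, then $v$ has degree one, again a contradiction. Hence $N_0\geq1$.

(c) Take the centre to be $0$, assume $u\not\equiv 0$, and extend $u$ homogeneously to $\R^n$. The frequency about any point tends to $1$ at infinity. By (b), $u$ is homogeneous of degree one about each of its zeros. So the zero set is a subspace along which $u$ is invariant, and as above it is a hyperplane. Then $u$ is linear on each side, and \eqref{E:squeeze} forces the two slopes to have the same size.
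\end{proof}

The following Liouville-type statement is the form in which we use Lemma \ref{lemma:class} at small scales.

\begin{lemma}\label{lemma:liouville}
For $\theta,\tau\in(0,1)$ there are $R_1\geq10$ and $\Lambda_1>0$, depending on $n,\theta,\tau$, with the following property. Suppose $V$ is flat in $C_{R_1}$, $0<\Lambda\leq\Lambda_1$, $(\dd)_{0,\rho}\leq\Lambda$ for $1\leq\rho\leq R_1$, and $(\qq)_{0,R_1}\leq\Lambda^{1+\theta}$. Let $\mathcal P$ be a non-empty set of hyperplanes, and put $e:=\dist^2(T_X,\mathcal P)$ and $\bar e:=|B_1|^{-1}\int_{C_1}e\ext\mu$. Then
$$\int_{C_5\cap\{e>16\bar e\}}e\ext\mu\leq\tau\Lambda.$$
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $R_1=j$, and with $\Lambda_j\to0$ so fast that $\qq_j(B_j)\leq\Lambda_j^{1+\theta/2}$. We claim that, for some $p_1,p_2\in\R^n$, the unordered pair $\{Df_1,Df_2\}/\sqrt\Lambda$ converges to $\{p_1,p_2\}$ in $L^2_{\textnormal{loc}}(\R^n)$.

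By Lemma \ref{lemma:sep}(a), $Dw_j/\sqrt{\Lambda_j}$ converges strongly to the gradient of an entire harmonic function. This gradient has bounded $L^2$ averages on large balls, so it is constant. If the average of $u_j/\sqrt{\Lambda_j}$ over $B_4$ tends to infinity, then so does its average over every larger ball. The same argument then applies to $u_j$, by Lemma \ref{lemma:split}.

Otherwise, \eqref{E:height} gives a neck-free blow-up $(w,u)$ on $\R^n$, after a vertical translation. If $u$ has no zero, it is positive and harmonic, hence constant. If $u(y)=0$ and $u\not\equiv0$, then Lemma \ref{lemma:class}(b) gives $\rho^{1-n}\int_{\partial B_\rho(y)}u^2\lesssim\rho^2$ for large $\rho$. This forces $N(y,\cdot)\equiv1$, and Lemma \ref{lemma:class}(c) applies. The claim follows.

Let $P_i$ be the hyperplane of slope $\sqrt\Lambda p_i$. By the claim and \eqref{E:bad}, we have $\int_{C_5}\min_i|T_X-P_i|^2\ext\mu=o(\Lambda)$, and $\dist(P_i,\mathcal P)\leq2\sqrt{\bar e}+o(\sqrt\Lambda)$ for both $i$. Hence $\int_{C_5}(\sqrt e-2\sqrt{\bar e})_+^2\ext\mu=o(\Lambda)$. On $\{e>16\bar e\}$ the integrand is at least $e/4$, which is a contradiction.
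\end{proof}

\section{The Strict Signed Excess Inequality}\label{sec:signed}

We need a version of Theorem \ref{thm:C} whose error involves only the region of large tilt. Let $V$ be flat in $C_4$ and let $\Lambda_0\geq\dd(B_4)$ be positive. With $s_0$ as in \eqref{E:s0}, define
$$\sss^\sharp:=\sss-\pi_\#\big(s_0(g)1_{\{g\leq\Lambda_0\}}\mu\big),\qquad\qq^\sharp:=\pi_\#\big(g^21_{\{g>\Lambda_0\}}\mu\big),\qquad\CN:=\int_{C_4\cap\{g>\Lambda_0\}}g\ext\mu.$$

\begin{theorem}\label{thm:signed}
There are $c_*>0$, $\gamma\in(0,1/4)$ and $C<\infty$, depending only on $n$, such that if $\Lambda_0$ is sufficiently small (depending on $n$) and $\phi$ is as in Theorem \ref{thm:C}, then
$$\int\phi\ext\sss^\sharp+c_*\int\phi\ext\qq^\sharp\leq C\Lambda_0^\gamma\CN.$$
\end{theorem}

Theorem \ref{thm:C} follows on taking $\Lambda_0=\dd(B_4)$. When this number is zero or is not small, Theorem \ref{thm:C} is immediate from \eqref{E:bad}.

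\subsection{Set-Up}
Let $b:=1/2n$. We will fix a small $\eta=\eta(n)$, and then take $\Lambda_0$ small depending on $\eta$. Put
$$\lambda:=\eta^{1-b},\qquad c_*:=\eta^{1-b/4},\qquad\vartheta:=\eta^{-b/4},\qquad p:=\eta^{b/8}\lambda,\qquad\varpi:=\Lambda_0^{1/2n}.$$
In this section implicit constants do not depend on $\eta$.

For $y\in B_2$ let $\Lambda(y,\rho):=\sup_{\rho\leq t\leq1}(\dd)_{y,t}$, so that $M(y)=\Lambda(y,0^+)$. If $\sqrt{\Lambda_0}\leq\ell\leq\eps_0$ and $M(y)>\ell$, define the \emph{stopping radius}
$$r=r(y,\ell):=\sup\{\rho\leq1:(\dd)_{y,\rho}>\ell\}.$$
Then $r\lesssim\varpi$ and $(\dd)_{y,r}=\Lambda(y,r)=\ell$. Also $V$ is flat in $C_\rho(y)$ for $r\leq\rho\leq1$, and so
\begin{equation}\label{E:stop}
\ell|B_r|\leq2\int_{C_r(y)\cap\{g>\ell/5\}}g\ext\mu.
\end{equation}

Let $\kappa:=|\sss^\sharp|+\qq^\sharp$. Off $\Sigma$ we have $\kappa\leq2\qq^\sharp$, by \eqref{E:s0}. Covering $\Sigma$ by stopping balls of level $\eps_0$, and using \eqref{E:stop} and \eqref{E:bad}, we get
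\begin{equation}\label{E:kappa}
\kappa(B_2)\lesssim\CN,\qquad (\kappa)_{y,\rho}\lesssim\Lambda(y,\rho)\quad\text{if }\rho\leq\tfrac12\text{ and }\Lambda(y,\rho)\leq\eps_0.
\end{equation}

We first show that tilts below $\eta$ contribute little to $\qq^\sharp$.

\begin{lemma}\label{lemma:shallow}
We have $\displaystyle\int_{\{\Lambda_0<g\leq\eta\}}\phi g^2\ext\mu\lesssim\eta^{1-b/8}\int\phi\ext\qq^\sharp+\varpi\CN$.
\end{lemma}

\begin{proof}
Let $G(\ell):=\int_{\{g>\ell\}}\phi g\ext\mu$ and $\theta:=b/8$. For $\tau$ to be chosen, let $R_1,\Lambda_1$ be as in Lemma \ref{lemma:liouville}, and assume $\eta\leq\Lambda_1$. Fix $\ell\in[\sqrt{\Lambda_0},\eta]$. By Lemma \ref{lemma:known}(iii) and Lebesgue differentiation, $g\leq\ell$ holds $\mu$-a.e.\ over $\{M\leq\ell\}$. Choose disjoint stopping balls $B_k$ of level $\ell$ such that the balls $5B_k$ cover $\{M>\ell\}\cap B_1$. The oscillation of $\phi$ on $5R_1B_k$ is $\lesssim R_1\varpi$.

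If $\qq(R_1B_k)\leq\ell^{1+\theta}|R_1B_k|$, we apply Lemma \ref{lemma:liouville} with $e=g$, followed by \eqref{E:stop}. Each remaining ball has $\qq^\sharp(R_1B_k)\geq\frac12\ell^{1+\theta}|R_1B_k|$, since $\qq-\qq^\sharp\leq\Lambda_0\dd$. For these we apply Vitali's lemma to the balls $R_1B_k$ and use $\dd(5R_1B_k)\leq\ell|5R_1B_k|$. Altogether,
$$G(16\ell)\leq C\tau G(\ell/5)+C\ell^{-\theta}\int\phi\ext\qq^\sharp+C(n,\tau)\varpi\CN.$$
Integrate over $\ell\in[\sqrt{\Lambda_0},\eta]$, and use $G\leq\CN$ on $[\Lambda_0,16\sqrt{\Lambda_0}]$. For small $\tau=\tau(n)$ the first term on the right is absorbed. This bounds $\int_{\Lambda_0}^\eta G$ by the right side of the lemma. The left side is at most $\Lambda_0\CN+\int_{\Lambda_0}^\eta G$.
\end{proof}

\subsection{Contact Points}

\begin{lemma}\label{lemma:contact}
Let $\sigma$ be a signed measure supported in $\overline B_1$, with $\sup_{y,\rho}\rho^{1-n}|\sigma|(B_\rho(y))<\infty$. Let $\mathcal K$ be the set of $y\in\overline B_1$ such that $\int_0^r\rho^{1-n}\sigma(B_\rho(y))\ext\rho\geq0$ for all $r\leq1$. Then $\sigma(\R^n)\leq\sigma^+(\mathcal K)$.
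\end{lemma}

\begin{proof}
Let $\sigma_t$ be a mollification of $\sigma$. Let $v$ minimise $\int\frac12|Dv|^2+\sigma_tv$ among non-negative functions in $W^{1,2}_0(B_3)$. By the regularity theory of the obstacle problem (\cite[Chapter IV]{KS}), $v\in W^{2,q}(B_3)$ for all $q<\infty$. Moreover $\Delta v\leq\sigma_t$, with equality in $\{v>0\}$, and $\Delta v=0$ a.e.\ in $\{v=0\}$. As $v\geq0$ vanishes on $\partial B_3$, we have $\int\Delta v\leq0$. Therefore $\sigma(\R^n)\leq\int_{\{v=0\}}\sigma_t$.

If $v(y)=0$, the spherical means of $v$ about $y$ are non-negative. So at each point of $\{v=0\}\cap\spt\,\sigma_t$, the inequalities defining $\mathcal K$ hold with $\sigma_t$ in place of $\sigma$. By the growth assumption, the integrals defining $\mathcal K$ are continuous in $y$, and those for $\sigma_t$ converge to them uniformly. Thus $\mathcal K$ is compact, and $\{v=0\}\cap\spt\,\sigma_t$ lies in any given neighbourhood of $\mathcal K$ for small $t$. Let $t\to0$.
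\end{proof}

We apply this to $\sigma:=\phi(\sss^\sharp+c_*\kappa)$; the growth assumption holds as in Section \ref{sec:radial}. Let
$$\mathcal K':=\mathcal K\cap\{\phi\geq\sqrt\varpi\}\cap\{M>\eta\}.$$
If $y\in\mathcal K'$ and $r\lesssim\varpi$, then $|\phi-\phi(y)|\leq\frac12c_*\phi(y)$ on $B_r(y)$. Since $\sss\geq\sss^\sharp$, the function $S$ centred at $y$ obeys
\begin{equation}\label{E:contact}
S(r)\geq-2c_*\int_0^r\rho^{1-n}\kappa(B_\rho(y))\ext\rho.
\end{equation}
The next lemma is the heart of the proof. It says that, about a contact point, the distance between the sheets is controlled by the tilt.

\begin{lemma}\label{lemma:height}
Let $y\in\mathcal K'$, $\sqrt{\Lambda_0}\leq\ell\leq\eta\lambda$ and $\bar r:=r(y,\ell)$. Suppose that
\begin{equation}\label{E:good}
(\kappa)_{y,\rho}\leq\vartheta\Lambda(y,\rho)^{1+p}\qquad\text{whenever }\Lambda(y,\rho)\leq\eta^{1/4}
\end{equation}
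holds for all $\rho\leq8\bar r$. Then $\textnormal{osc}_{C_{4\bar r}(y)}\,z\lesssim\bar r\sqrt{\ell/\lambda}$.
\end{lemma}

\begin{proof}
Let $\Lambda_*:=\min\{M(y)/C_0,\eta^{1/4}\}\geq\eta/C_0$, with $C_0=C_0(n)$ large. Translate and rescale so that $y=0$, $r(y,\Lambda_*)=1/2$, and $z=0$ at some point of $\spt\,\mu\cap C_{1/2}$. Then $\bar r\geq1$. Write $\Lambda(\rho):=\Lambda(y,\rho)$.

For $1/2\leq\rho\leq8\bar r$, the varifold cannot split in $C_{2\rho}$, as that would give $M(y)\leq C\Lambda_*<C_0\Lambda_*$. Hence
\begin{equation}\label{E:nosplit}
\sup_{C_\rho}z^2\lesssim\rho^2\Lambda(\rho)^{1/n}\qquad\text{for }1/2\leq\rho\leq8\bar r.
\end{equation}
We use Section \ref{sec:radial} with $r_0=1$ and $U_0=C\Lambda_*^{1/n}$. Note that $U(\rho)\leq\rho^2$ on $[1,8\bar r]$. Put $K_0:=\int_0^1\rho^{1-n}\kappa(B_\rho)\ext\rho$.

\emph{Step 1: the initial scale.} We claim that
\begin{equation}\label{E:start}
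c_*K_0+\lambda U_0=o(1)P(1)\qquad\text{as }\eta\to0,\text{ uniformly in }V\text{ and }y.
\end{equation}
Suppose first that $\Lambda_*=\eta^{1/4}$. On $[1/2,1]$ we have $H\lesssim1$ and $\dd(B_\rho)\gtrsim\Lambda_*$. So \eqref{E:CS} with $k=c\Lambda_*$ gives $P(1)\gtrsim\eta^{1/2}$. By \eqref{E:nosplit} and the monotonicity formula, $\mm(B_\rho)\lesssim\rho^{n-1}$ for $\rho\leq1$, so $K_0\lesssim1$. As $c_*,\lambda\leq\eta^{3/4}$, \eqref{E:start} follows.

Otherwise $M(y)=C_0\Lambda_*$, and $V$ is flat about $y$ at all small scales. By \eqref{E:kappa}, $K_0\lesssim\Lambda_*$. So $\mt(B_1)\geq-Cc_*\Lambda_*$, by \eqref{E:PS} and \eqref{E:contact}. Also $|\mt|(B_\rho)\lesssim\dd(B_{2\rho})$ by \eqref{E:bad}. Integrating \eqref{E:beta} over $(0,1)$, with $\beta=\beta(n)>0$ small, gives
$$\int_{C_1}\varrho^{\beta-n}\nu_\varrho^2\ext\mu\geq(1-C\beta)\int_0^1\rho^{\beta-n-1}\dd(B_\rho)\ext\rho-C(\beta+c_*)\Lambda_*\gtrsim\Lambda_*.$$
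The cylinder $C_t$ contributes at most $Ct^\beta\Lambda_*$ to the left side. Choosing $t=t(n)$ small, we get $P(1)\gtrsim\Lambda_*$. Since $\lambda\Lambda_*^{1/n-1}\lesssim\eta^b$, \eqref{E:start} follows again.

\emph{Step 2: the error terms.} Put $I(r):=\int_{1/2}^r\Lambda(t)^{1+p}\,t\ext t$. We have $c_*\vartheta=\lambda\eta^{b/2}$. Since $\eta^p\to1$, we also have $\Lambda(t)^{1/n}\lesssim\eta^{b/2}\Lambda(t)^p$ for $t\geq1/2$. Use \eqref{E:contact} and \eqref{E:good} for $S$, and \eqref{E:nosplit} on dyadic annuli for $Z$. On $[1,8\bar r]$ this gives
\begin{equation}\label{E:errors}
S\geq-2c_*K_0-C\lambda\eta^{b/2}I,\qquad Z\lesssim\eta^{b/2}I.
\end{equation}
Let $\omega(\rho):=(U(\rho)/\rho^2)^p\leq1$, and set
$$A_1:=\int_1^{8\bar r}\omega\dot U\frac{\mathrm d\rho}{\rho^{1+\lambda}},\qquad A_2:=\int_1^{8\bar r}\omega U\frac{\mathrm d\rho}{\rho^{1+\lambda}}.$$
As $\bar r$ is a stopping radius, for each $t\in[1/2,\bar r]$ there is $t_1\in[t,\bar r]$ with $(\dd)_{0,t_1}\geq\Lambda(t)/2$. For $\rho\in[3t_1,4t_1]$, both $U(\rho)$ and $\dot U(\rho)$ are $\gtrsim\rho^2\Lambda(t)$. Therefore
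$$\Lambda(t)^{1+p}\lesssim\int_{\max\{t,1\}}^{8\bar r}\omega\dot U\rho^{-3}\ext\rho.$$
Apply Fubini's theorem, and use that $\Lambda$ is non-increasing to handle $t\in[\bar r,8\bar r]$. We get
\begin{equation}\label{E:fubini}
\lambda\int_1^{8\bar r}I\frac{\mathrm d\rho}{\rho^{1+\lambda}}\leq\int_{1/2}^{8\bar r}\Lambda(t)^{1+p}t^{1-\lambda}\ext t\lesssim A_1,\qquad I(8\bar r)\lesssim U(8\bar r).
\end{equation}

\emph{Step 3: monotonicity.} Let $\epsilon_1:=p/\lambda=\eta^{b/8}$. Integrating the derivative of $\rho^{-\lambda-2p}U^{1+p}$ gives $(\lambda+2p)A_2\leq(1+p)A_1+U_0$. Hence $\lambda A_2\leq(1-\epsilon_1)A_1+U_0$.

Take $\epsilon=\epsilon_1\omega$ in \eqref{E:weiss}. The first two terms there contribute at least
$$\frac{\epsilon_1\lambda}2(A_1-\lambda A_2)-\frac{\epsilon_1^2\lambda^2}4A_2\geq\frac14\lambda\eta^{b/4}A_1-\lambda U_0.$$
By \eqref{E:errors} and \eqref{E:fubini}, the last two contribute at least $-4c_*K_0-C\lambda\eta^{b/2}A_1$. For small $\eta$ the total coefficient of $A_1$ is positive. Since $F(1)\geq P(1)-2c_*K_0-\lambda U_0$, \eqref{E:start} gives $F(8\bar r)\geq P(1)/2\geq4c_*K_0$.

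On the other hand, $F=r^{2-n}\mt(B_r)-(2-\lambda)S-\lambda U/4$ by \eqref{E:PS}. So \eqref{E:bad}, \eqref{E:errors} and \eqref{E:fubini} give
$$F(8\bar r)\leq C\ell\bar r^2+4c_*K_0-\lambda\big(\tfrac14-C\eta^{b/2}\big)U(8\bar r).$$
Thus $U(8\bar r)\lesssim\ell\bar r^2/\lambda$. The same bound follows for $Z(8\bar r)$, then for $H(8\bar r)$, and hence for $\sup_{C_{4\bar r}}z^2$.
\end{proof}

This height bound yields a reverse H\"older inequality, which we iterate as in Gehring's lemma (\cite{Geh}).

\begin{lemma}\label{lemma:pack}
Let $A\subset\mathcal K'$ be Borel, and let $A^+$ be its $C\varpi$-neighbourhood. If $\eta$ is small, there is $\gamma_1=\gamma_1(n,\eta)>0$ such that $\kappa(A)\leq\eta^2\kappa(A^+)+C\Lambda_0^{\gamma_1}\CN$.
\end{lemma}

\begin{proof}
Let $L:=C_2/\lambda$, with $C_2=C_2(n)$ large. Put $\ell_j:=\eta L^{-j}$ and $r_j(y):=r(y,\ell_j)$ for $0\leq j\leq J$, where $J$ is the last index with $\ell_J\geq\sqrt{\Lambda_0}$. Then $r_{j+1}\geq8r_j$.

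For $y\in A$ let $j(y)$ be the largest $j\leq J$ such that \eqref{E:good} holds for all $\rho\leq r_j(y)$. By \eqref{E:kappa}, \eqref{E:good} can only fail where $\vartheta\Lambda(y,\rho)^p\leq C$. So $j(y)\geq2$, and
\begin{equation}\label{E:late}
\ell_{j+1}^{\,p}\leq C/\vartheta\qquad\text{if }j(y)=j<J.
\end{equation}
Fix $j$, let $A_j:=\{y\in A:j(y)=j\}$, and put $\Omega_i:=\bigcup_{y\in A_j}B_{2r_i(y)}(y)$. These open sets increase with $i$.

Let $1\leq i\leq j-1$, $y\in A_j$, $r:=r_i(y)$ and $B:=B_{2r}(y)$. Suppose a ball $B_{2r'}(y')$ of $\Omega_{i-1}$ meets $B$. Then $r'\leq r$, since otherwise $\ell_{i-1}|B_{r'}|\leq\dd(B_{5r'}(y))\leq\ell_i|B_{5r'}|$. So Vitali's lemma gives
$$\mm(B\cap\Omega_{i-1})\lesssim\dd(B_{5r}(y))/\ell_{i-1}\lesssim|B|/L.$$
Use \eqref{E:fv} with $\Phi=(z-z_0)\zeta(x)$, where $\zeta$ is a cut-off function for $B$ and $z_0$ is a height attained over $B$. With Lemma \ref{lemma:height} we get
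$$\ell_i|B|\lesssim\sqrt{\frac{\ell_i}\lambda}\int_{\pi^{-1}(B)}\sqrt g\ext\mu\lesssim\frac{\ell_i|B|}{\sqrt{\lambda L}}+\Big(\frac{\ell_i|B|}\lambda\,\dd(B\setminus\Omega_{i-1})\Big)^{1/2}.$$
For large $C_2$ this says $\dd(B\setminus\Omega_{i-1})\gtrsim\lambda\ell_i|B|\gtrsim\lambda\,\dd(5B)$. By Vitali's lemma, $\dd(\Omega_{i-1})\leq(1-c\lambda)\dd(\Omega_i)$.

Define $p_1$ by $L^{-p_1}=1-c\lambda$. As $\eta\to0$ we have $p_1/p\to\infty$ and $\eta^{p_1}\to1$. By \eqref{E:kappa} and iteration,
$$\kappa(A_j)\leq\kappa(\Omega_0)\lesssim\dd(\Omega_0)\lesssim\ell_{j+1}^{\,p_1}\,\dd(\Omega_{j-1}).$$
If $j=J$, the right side is $\lesssim\Lambda_0^{p_1/2}\CN$, by \eqref{E:stop}.

If $j<J$, each $y\in A_j$ has a radius $\rho\in(r_j,r_{j+1}]$ with $(\kappa)_{y,\rho}>\ell_{j+1}^{1+p}$. Two applications of Vitali's lemma give
$$\dd(\Omega_{j-1})\lesssim\ell_{j-1}|\Omega_{j-1}|\lesssim L^2\ell_{j+1}^{-p}\kappa(A^+).$$
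Summing the geometric series over the indices allowed by \eqref{E:late}, we obtain
$$\sum_{j<J}\kappa(A_j)\lesssim L^2\lambda^{-1}(C/\vartheta)^{p_1/p-1}\kappa(A^+).$$
Since $p_1/p\to\infty$, the coefficient tends to $0$ faster than any power of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signed}]
By Lemma \ref{lemma:contact},
$$\int\phi\ext\sss^\sharp+c_*\int\phi\ext\kappa\leq2\int_{\mathcal K}\phi\ext\kappa.$$
The part of $\mathcal K$ where $\phi<\sqrt\varpi$ contributes $\lesssim\sqrt\varpi\CN$. On $\{M\leq\eta\}$ we have $\kappa\leq2\qq^\sharp$, and $g\leq\eta$ a.e.\ over this set, so Lemma \ref{lemma:shallow} applies. For the rest, apply Lemma \ref{lemma:pack} to $\mathcal K'\cap\{\phi>t\}$ and integrate in $t\in(0,1)$. Altogether, for some $\gamma=\gamma(n,\eta)\in(0,1/4)$,
$$\int_{\mathcal K}\phi\ext\kappa\lesssim\big(\eta^{1-b/8}+\eta^2\big)\int\phi\ext\kappa+\Lambda_0^\gamma\CN.$$
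As $c_*=\eta^{1-b/4}$, the first term is absorbed when $\eta=\eta(n)$ is small. This proves the theorem, with $c_*/2$ in place of $c_*$.
\end{proof}

\section{A One-Sided \L ojasiewicz Inequality}\label{sec:loj}

Fix a smooth $\psi:[0,\infty)\to[0,1]$ with $\psi'<0$ on $[0,1)$ and $\psi=0$ on $[1,\infty)$. Define
$$W(r):=r^{-n}\int\psi(|X|^2/r^2)\ext\mu-2\int_{\R^n}\psi(|x|^2),\qquad\delta(r)^2:=r^{-n-2}\int_{B^{n+1}_r}|X^\perp|^2\ext\mu,$$
$$\E(r):=\min_{P_1,P_2}\,r^{-n}\int_{B^{n+1}_r}\min_i|T_X-P_i|^2\ext\mu,$$
where $P_1,P_2$ range over hyperplanes through $0$. The monotonicity formula reads $\dot W=-2r^{-n-2}\int\psi'(|X|^2/r^2)|X^\perp|^2\ext\mu$. So $W$ is non-decreasing, and $W(0^+)$ is a positive multiple of $\Theta_V(0)-2$.

Let $d(V,V')$ be the supremum of $|\int\zeta\ext\|V\|-\int\zeta\ext\|V'\||$ over functions $\zeta$ supported in $B^{n+1}_1$ with $\Lip(\zeta)\leq1$. Set $K:=64$ and $R:=K^2$.

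\begin{theorem}\label{thm:loj}
There are $\eps_1,\beta\in(0,1/3)$ and $C<\infty$, depending only on $n$, such that the following holds. Let $V$ be a stationary integral $n$-varifold in $B^{n+1}_R$ with $W(1)\geq0$ and $d((\eta_{0,R})_\#V,2|\R^n\times\{0\}|)\leq\eps_1$. Write $\E:=\E(K/2)$ and $\delta:=\delta(R)$. Then
\begin{align}
W(1)&\leq C(\delta+\E)^{1+\beta},\label{E:L1}\\
\E(1/2)&\leq\tfrac12\E+C\delta.\label{E:L2}
\end{align}
\end{theorem}

The proof occupies this section. We take $\beta:=\gamma/((n+1)(n+4+\gamma))$ and argue by contradiction. Thus we consider a sequence $V_j\to2|\R^n\times\{0\}|$ for which one of the two inequalities fails with $C=j$. We may assume $\delta\leq1$. Cylinders are understood to be intersected with $B^{n+1}_{R/2}$.

We first record an identity. Taking $\Phi=z\psi(|X|^2)$ in \eqref{E:fv} gives $\int\frac12\psi g+\psi'z^2\ext\mu=\int\psi'z\,e_{n+1}\cdot X^\perp\ext\mu$. Hence, for any threshold $\Lambda_0$,
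\begin{equation}\label{E:W}
W(1)=\int\psi(|x|^2)\ext\sss^\sharp+\int Q\ext\mu+\int\psi'(|X|^2)\,z\,e_{n+1}\cdot X^\perp\ext\mu,
\end{equation}
where
$$Q:=\psi(|x|^2)s_0(g)1_{\{g\leq\Lambda_0\}}+\big(\psi(|X|^2)-\psi(|x|^2)\big)\big(1-\tfrac g2\big)-\psi'(|X|^2)z^2.$$
Note that $|Q|\lesssim\Lambda_0g+z^2g+z^4$. We will use \eqref{E:W} at other fixed scales, by rescaling.

\subsection{Reduction to a Pair of Hyperplanes}
Choose coordinates so that $\{z=0\}$ minimises $\int_{B^{n+1}_1}\dist^2(X,P)\ext\mu$ among hyperplanes $P$ through $0$. Let $E^2$ be the minimum. Use the vector field $z^2\chi(|X|)X$, where $\chi(s):=(1-s^2/R^2)_+^k$. This gives
$$\int z^2|\chi'||X|\ext\mu\leq(n+3)\int z^2\chi\ext\mu+C(n,k)\delta^2.$$
For large $k=k(n)$ we have $|\chi'(s)|s\geq(n+4)\chi(s)$ when $s\geq1$. Therefore $\int_{B^{n+1}_{R/2}}z^2\ext\mu\lesssim E^2+\delta^2$.

Suppose $\delta\geq E^{3/2}$. Then $\dd(B_4)\lesssim\delta^{4/3}$ by \eqref{E:sup}. So $\E(1/2)\lesssim\delta$, and $W(1)\leq\int\psi(|x|^2)\ext\mt\lesssim\delta^{4/3}$. Both inequalities then hold with a bounded constant.

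We may therefore assume $\delta<E^{3/2}$. Let $(w,u)$ be the blow-up of $V_j$ by $E_j$. On a graph, $|X^\perp|$ is comparable to $|x\cdot Df_i-f_i|$, so $w$ and $u$ are homogeneous of degree one. Thus $w$ is linear. The choice of coordinates forces $w=0$, and hence $u\not\equiv0$.

Apply \eqref{E:W} and Theorem \ref{thm:signed} at scale $K$, with $\Lambda_0=CE^2$. Since $W(K)\geq0$,
$$\int\psi(|x|^2/K^2)\ext\qq\lesssim E^{2+2\gamma}+E^4+E\delta\lesssim E^{2+2\gamma}.$$
So the blow-up is neck-free in $B_K$. By Lemma \ref{lemma:class}, $u$ is the absolute value of a non-zero linear function there, and the gradients converge strongly. It follows that $\E=o(E^2)$, and that the hyperplanes attaining $\E$ are within $o(E)$ of the two hyperplanes forming $\{z=\pm Eu\}$.

Write $x=(t,y)\in\R\times\R^{n-1}$. After a rotation we have reached the following situation, which we assume from now on:
\begin{itemize}
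\item the hyperplanes attaining $\E$ are $P_\pm=\{z=\pm at\}$, where $a=a_j\to0$;
\item $V$ is flat in $C_{20}$, where $|z|\lesssim a$, and its blow-up by $a$ is $(0,|t|)$;
\item $\E=o(a^2)$ and $\delta=o(a)$.
\end{itemize}
Put $e:=\min_\pm|T_X-P_\pm|^2$ and $\Xi:=\delta+\E$. Note that $g\leq2a^2+2e$.

\subsection{Separating the Sheets}
The varifold may still have necks, even far from the axis $P_+\cap P_-$. We therefore separate the sheets only outside a small set.

\begin{lemma}\label{lemma:step}
For $\tau>0$ there is $\eta_1=\eta_1(n,\tau)>0$ such that the following holds. Let $0<a\leq\eta_1$, and let $V'$ be flat in $C_8$ with $\int_{C_8}e\ext\|V'\|\leq\eta_1a^2|B_8|$. Then there are functions $l_i=\iota_iat+c_i$, with $\iota_i\in\{\pm1\}$ and $c_i\in\R$, such that the functions $w,u$ associated with $V'$ obey
$$\int_{B_1}\big|2w-(l_1+l_2)\big|+\big|2u-|l_1-l_2|\big|\leq\tau a.$$
\end{lemma}

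\begin{proof}
Take a sequence with $\eta_1\to0$. Then $\qq(B_8)=o(a^2)$, and $\dist(Df_i/a,\{\pm e_1\})\to0$ in $L^2(B_4)$. By Lemma \ref{lemma:sep}(a), $Dw/a$ converges strongly to a harmonic gradient with values in $\{0,\pm e_1\}$, which must be constant. If it is $\pm e_1$, then $Du/a\to0$, and the conclusion holds with $\iota_1=\iota_2$.

Otherwise $\dist(Du/a,\{\pm e_1\})\to0$ in $L^2$. If $\bar u/a\to\infty$, Lemma \ref{lemma:sep}(b) applies with $\sigma=\bar u/2$. Then $Du/a$ converges to a constant $\pm e_1$, and the conclusion holds.

If $\bar u/a$ is bounded, we obtain a blow-up on $B_3$ after a vertical translation. Its second component $u_\infty$ depends only on $t$ and has $|Du_\infty|\leq1$. By \eqref{E:blow}, $\Delta(u_\infty^2)=2$. So $u_\infty^2=(t-t_0)^2+c_0$ with $c_0\geq0$. If $c_0>0$, then Lemma \ref{lemma:sep}(b), with $\sigma$ a small multiple of $a$, makes $u_\infty$ harmonic, which it is not. Hence $u_\infty=|t-t_0|$, and the conclusion holds.
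\end{proof}

\begin{lemma}\label{lemma:sheets}
There are $\eta_1=\eta_1(n)>0$ and, for large $j$, a set $\Sigma'\subset B_8$ and functions $v_\pm$ on $B_8$ with the following properties. We have $|v_\pm|+|Dv_\pm|\leq a/2$, and over $B_8\setminus\Sigma'$ the varifold $V$ is the sum of the graphs of $\pm at+v_\pm$. For $r\leq8$,
\begin{equation}\label{E:bad2}
\E'(r):=\big(a^2\Leb+a^2\mm+\dd+|\mt|\big)(\Sigma'\cap B_r)\lesssim\int_{C_{r+1/8}\cap\{e>\eta_1a^2/5\}}e\ext\mu\lesssim\E.
\end{equation}
Moreover $\int_{B_8}|Dv_\pm|^2\lesssim\E$.
\end{lemma}

\begin{proof}
Take $\tau=\tau(n)$ small and $\eta_1$ from Lemma \ref{lemma:step}. Let $\Sigma'$ be the set of $x\in B_8$ such that $\int_{C_\rho(x)}e\ext\mu>\eta_1a^2|B_\rho|$ for some $\rho\leq2$. Let $x\notin\Sigma'$. By induction on scales, $V$ is flat in $C_\rho(x)$ and $(\dd)_{x,\rho}\leq7a^2$ for all $\rho\leq2$. In particular $x\notin\Sigma$, and the functions $f_i$ given by Lemma \ref{lemma:known} in $C_{20}$ also serve in these cylinders, since \eqref{E:bad} holds for them there. So Lemma \ref{lemma:step} provides, for each dyadic $\rho\leq1/4$, a pair $\{l_1,l_2\}$ which is $C\tau a\rho$-close to $\{f_1,f_2\}$ on average over $B_\rho(x)$. For $\rho=1/4$ we may take $\{\pm at\}$.

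Suppose two such pairs are $C\tau a\rho$-close on average over a ball of radius $\rho$, and one has the form $\{\pm at+c_\pm\}$. Comparing the sums shows that the other has this form too. Comparing also the functions $|2at+c_+-c_-|$ shows that the constants $c_\pm$ of the two pairs differ by $\lesssim\tau a\rho$.

Hence the constants $c_\pm$ at $x$ converge as $\rho\to0$, to limits $v_\pm(x)$ with $|v_\pm(x)|\lesssim\tau a$. By continuity of $f$, $\{f_1(x),f_2(x)\}=\{\pm at+v_\pm(x)\}$. Comparing two points $x,x'$ at scale $|x-x'|$ gives $|v_\pm(x)-v_\pm(x')|\lesssim\tau a|x-x'|$. Extend $v_\pm$ to $B_8$ with the same bounds.

About $x\in\Sigma'$ take the largest ball $B$ with $\int_{\pi^{-1}(B)}e\ext\mu=\eta_1a^2|B|$. Its radius is $o(1)$, as $\E=o(a^2)$. By \eqref{E:bad}, the measure in \eqref{E:bad2} gives $5B$ mass $\lesssim a^2|B|$. Arguing as for \eqref{E:stop} and using Vitali's lemma gives \eqref{E:bad2}. Finally, over $B_8\setminus\Sigma'$ the function $e$ is comparable to $|Dv_\pm|^2$ on the corresponding graph.
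\end{proof}

We next derive an equation for each sheet. Let $\mathcal A(\xi):=\xi/\sqrt{1+|\xi|^2}$ and $\langle\xi,\xi'\rangle_a:=\xi\cdot D\mathcal A(ae_1)\xi'$, noting that $D\mathcal A$ is even. Let $\zeta\in C^1_c(B_r)$, with $r\leq8$. Use \eqref{E:fv} with $\Phi=\zeta$ and with $Y=\zeta e_1$, and replace $V$ over $\Sigma'$ by the graphs of $F_\pm:=\pm at+v_\pm$. This gives
$$a\Big|\sum_\pm\int\mathcal A(DF_\pm)\cdot D\zeta\Big|+\Big|\sum_\pm\int\sqrt{1+|DF_\pm|^2}\,\partial_t\zeta-\partial_tF_\pm\,\mathcal A(DF_\pm)\cdot D\zeta\Big|\lesssim\E'(r)\Lip(\zeta).$$
Expand about $\pm ae_1$. The constant terms integrate to zero. The linear terms are $\sum_\pm\langle Dv_\pm,D\zeta\rangle_a$ in the first integral and $\sum_\pm\mp a\langle Dv_\pm,D\zeta\rangle_a$ in the second. Writing $|Dv|^2:=|Dv_+|^2+|Dv_-|^2$, we conclude that
\begin{equation}\label{E:eq}
\Big|\int\langle Dv_\pm,D\zeta\rangle_a\Big|\lesssim\frac1a\Big(\int|Dv|^2|D\zeta|+\E'(r)\Lip(\zeta)\Big).
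\end{equation}
By approximation this also holds for Lipschitz $\zeta$.

In particular, the constant coefficient operator associated with $\langle\cdot,\cdot\rangle_a$ maps $v_\pm$ to the divergence of a vector measure of mass $\lesssim\E/a$. Convolving with the gradient of the fundamental solution, we find a solution $h_\pm$ of the homogeneous equation with $\|v_\pm-h_\pm\|_{L^1(B_8)}\lesssim\E/a$.

Off $\Sigma'$ we have $|x\cdot Dv_\pm-v_\pm|\lesssim|X^\perp|$, and so $\|x\cdot Dv_\pm-v_\pm\|_{L^1(B_8)}\lesssim\delta+\E/a$. The function $x\cdot Dh_\pm-h_\pm$ also solves the homogeneous equation. By the mean value property and an integration by parts, its $C^2(B_6)$ norm is $\lesssim\delta+\E/a$. Integrating along rays gives linear functions $l_\pm$ such that
\begin{equation}\label{E:lin}
\|v_\pm-l_\pm\|_{L^1(B_6)}\lesssim\delta+\E/a,\qquad|Dl_\pm|^2+\|v_\pm\|^2_{W^{1,2}(B_6)}\lesssim\E+\delta^2.
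\end{equation}
The second estimate follows from the first and the Poincar\'e inequality, as $\E/a=o(\sqrt\E)$.

\subsection{Two Bounds for the Density Excess}
The first bound gains a power of $a$. Fix $\Lambda_0:=C_3a^2$, with $C_3=C_3(n)\geq9$ so large that $\Lambda_0\geq\dd(B_8)$.

\begin{lemma}\label{lemma:W1}
We have $W(1)+\qq^\sharp(B_{3/2})\lesssim a^\gamma\,\Xi$.
\end{lemma}

\begin{proof}
Use \eqref{E:W} at scale $2$. Where $g>\Lambda_0$ we have $g\leq4e$, so $\CN\lesssim\E$. By Theorem \ref{thm:signed}, the first term is at most $-c\,\qq^\sharp(B_{3/2})+Ca^{2\gamma}\E$. The last term is $\lesssim a\delta$.

For a function $F$ with $|F|\lesssim a$ and $|DF|\leq2a$, let $\mathcal Q(F)$ be the integral of $Q$ over its graph. By \eqref{E:bad2},
$$\int Q\ext\mu=\sum_\pm\mathcal Q(\pm at+v_\pm)+O(a^2\E).$$
The Lagrangian of $\mathcal Q$ is smooth, is supported in $|x|\leq2$, and vanishes to fourth order at $(F,DF)=0$. Taylor expansion and an integration by parts give
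$$\mathcal Q(\pm at+v)=\mathcal Q(\pm at)+a^3\int k_\pm v+O\big(a^2\|v\|^2_{W^{1,2}(B_2)}\big),$$
where $|k_\pm|\lesssim1$ and $k_\pm$ is supported in $\overline B_2$.

Applying \eqref{E:W} to a hyperplane of multiplicity two shows that $\mathcal Q$ vanishes on linear functions. Hence $\mathcal Q(\pm at)=0$ and $\int k_\pm l_\pm=0$. By \eqref{E:lin}, $|\int Q\ext\mu|\lesssim a^2\,\Xi$. As $0\leq W(1)\leq W(2)$, the lemma follows.
\end{proof}

The second bound gains a power of $\Xi$. It is a version of an estimate of Simon (\cite[Lemma 3.4]{Sim93}), with explicit dependence on the angle.

\begin{lemma}\label{lemma:W2}
We have $W(1)\lesssim a^{-n-4}\,\Xi^{1+1/(n+1)}$.
\end{lemma}

\begin{proof}
Let $\BC$ be the union of the hyperplanes $\{z=\pm at+l_\pm\}$, which meet at an angle $(2+o(1))a$. Let $D(X):=\dist(X,\BC)$. By \eqref{E:bad2} and \eqref{E:lin}, $\int_{C_6}D\ext\mu\lesssim\Xi/a$. The monotonicity formula gives $\sup_{C_5}D^{n+1}\lesssim\Xi/a$. So
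$$\mathcal F:=\int_{B^{n+1}_5}D^2\ext\mu\lesssim(\Xi/a)^{1+1/(n+1)}.$$
It suffices to prove $W(1)\lesssim a^{-n-2}\mathcal F$. For this we may assume $\mathcal F\leq ca^{n+2}$, with $c$ small.

For this proof only, rotate so that $\BC$ is symmetric about $\{z=0\}$ with axis $\{t=z=0\}$. Put $\xi:=(t,0,z)$ and $\varrho:=|\xi|$. We claim that
\begin{equation}\label{E:xi}
\int_{B^{n+1}_3}(\xi\cdot\nu)^2\ext\mu\lesssim a^{-n-2}\mathcal F.
\end{equation}
Consider a ball $B$ of radius $s/4$, centred at a point of $B^{n+1}_3$ with $\varrho=s>0$. If $\int_BD^2\ext\mu\geq c(as)^{n+2}$, then
$$\int_{B/4}(\xi\cdot\nu)^2\ext\mu\lesssim s^{n+2}\lesssim a^{-n-2}\int_BD^2\ext\mu.$$
Otherwise the monotonicity formula gives $D\leq as/10$ in $B/2$. There $V$ is the sum of two stationary varifolds, one near each hyperplane $P$ of $\BC$. On each of these $|\xi\cdot\nu|\lesssim D+s|T_X-P|$, so the Caccioppoli inequality gives $\int_{B/4}(\xi\cdot\nu)^2\ext\mu\lesssim\int_BD^2\ext\mu$. Summing over a cover with bounded overlap proves \eqref{E:xi}.

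Let $\chi\geq0$ be smooth, supported in $[1,2]$, with integral $1$. Define
$$\Psi(y):=\int_0^\infty\psi(s^2+|y|^2)\ext s,\qquad\omega(X):=\frac1\varrho\int_0^\varrho\big(\psi(s^2+|y|^2)-\Psi(y)\chi(s)\big)\ext s.$$
Then $\omega$ is smooth, non-negative and compactly supported in $B^{n+1}_3$. Hence $|D_y\omega|^2\lesssim\omega$, and $\varrho^{-1}\partial_\varrho\omega$ is bounded. Writing $\nu_y$ for the $y$-component of $\nu$, the first variation formula for $\omega\xi$ reads
$$\int\big(\psi(|X|^2)-\Psi\chi(\varrho)\big)\ext\mu=\int\Big(-\omega|\nu_y|^2+\frac{\partial_\varrho\omega}\varrho(\xi\cdot\nu)^2+(\xi\cdot\nu)\,\nu_y\cdot D_y\omega\Big)\ext\mu.$$
By Young's inequality and \eqref{E:xi}, the right side is at most $Ca^{-n-2}\mathcal F$.

Since $\mathcal F\leq ca^{n+2}$, in $B^{n+1}_4\cap\{\varrho>1/2\}$ the varifold is the sum of four stationary pieces, one near each half-hyperplane of $\BC$. Each piece is non-zero because the blow-up is $(0,|t|)$, so each converges with multiplicity one. By Allard's theorem, over the support of $\Psi\chi$ these pieces are normal graphs of $C^1$ norm $\lesssim\sqrt{\mathcal F}$. Passing to such a graph preserves $y$, and changes $\varrho$ and the area element only to second order. Therefore
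$$\int\Psi\chi\ext\mu=4\int_{\R^{n-1}}\Psi+O(\mathcal F)=2\int_{\R^n}\psi(|x|^2)+O(\mathcal F),$$
and the lemma follows.
\end{proof}

Take the geometric mean of Lemmas \ref{lemma:W1} and \ref{lemma:W2}, with weights proportional to $n+4$ and $\gamma$. The powers of $a$ cancel, and we obtain \eqref{E:L1} with a bounded constant.

\subsection{Decay of the Excess}
It remains to consider the case in which \eqref{E:L2} fails with $C=j$. Since $\E(1/2)\lesssim\E$, we then have $\E>0$ and $\delta=o(\E)$. So Lemma \ref{lemma:W1} gives $\qq^\sharp(B_{3/2})\lesssim a^\gamma\E$. We claim that
\begin{equation}\label{E:equi}
\int_{C_{5/4}\cap\{e>16sa^2\}}e\ext\mu=o(\E)\qquad\text{for each fixed }s\in(0,1).
\end{equation}
Up to a $\mu$-null set, the region of integration lies over balls $5B_k$ with the following properties. The $B_k$ are disjoint, they have radii $o(1)$, and each is the largest ball about its centre with $\int_{\pi^{-1}(B_k)}e\ext\mu=sa^2|B_k|$. On larger concentric balls, up to radius $1$, the varifold is flat and the average of $\dd$ is at most $\Lambda:=7a^2$.

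Fix $\tau\in(0,1)$ and apply Lemma \ref{lemma:liouville} with $\theta=\gamma/4$ and $\mathcal P=\{P_+,P_-\}$. The balls with $\qq(R_1B_k)\leq\Lambda^{1+\theta}|R_1B_k|$ contribute $\lesssim\tau\E/s$ in total. Each remaining ball has $\qq^\sharp(R_1B_k)\geq\frac12\Lambda^{1+\theta}|R_1B_k|$. By Vitali's lemma, these contribute $\lesssim a^{-\gamma/2}\qq^\sharp(B_{3/2})=o(\E)$. As $\tau$ is arbitrary, \eqref{E:equi} follows.

By \eqref{E:equi} and \eqref{E:bad2}, we have $\E'(1)=o(\E)$ and $a^{-1}\int_{B_1}|Dv|^3=o(\E)$. Put $\tilde v_\pm:=v_\pm-l_\pm$. By \eqref{E:lin}, this is $o(\sqrt\E)$ in $L^1$ and $O(\sqrt\E)$ in $W^{1,2}$, hence $o(\sqrt\E)$ in $L^2(B_1)$. Since $\Lip(\tilde v_\pm)\leq a$, we also have $\sup_{B_1}|\tilde v_\pm|=o(a)$.

Use the test function $\zeta^2\tilde v_\pm$ in \eqref{E:eq}, where $\zeta\in C^1_c(B_1)$ equals $1$ on $B_{1/2}$. Its gradient is $O(|Dv|)+o(a)$, so the right side of \eqref{E:eq} is $o(\E)$. We conclude that $\int_{B_{1/2}}|D\tilde v_\pm|^2=o(\E)$.

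Now use the hyperplanes $\{z=\pm at+l_\pm\}$ in the definition of $\E(1/2)$, and recall that $\E'(1)=o(\E)$. This gives $\E(1/2)=o(\E)$, contradicting the failure of \eqref{E:L2}. Theorem \ref{thm:loj} is proved. \qed

\section{Proof of the Main Theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $Z\in B_1^{n+1}$ have $\Theta_V(Z)\geq2$. Put $V_r:=(\eta_{Z,r})_\#V$, and centre $W,\delta,\E$ at $Z$. Then $W\geq0$. By the compactness and constancy theorems, as $\eps\to0$ the varifold $V$ approaches $\{z=0\}$ with multiplicity at most $2$. The existence of $Z$ forces the multiplicity to be $2$. So for each fixed $r\leq1$, the varifold $V_r$ approaches $2|\R^n\times\{0\}|$ in $B_1^{n+1}$, uniformly in $Z$.

Let $r_j:=K^{-j-3}$, $\delta_j:=\delta(Rr_j)$, $\E_j:=\E(Kr_j/2)$ and $x_j:=\delta_j+\E_j$. By inclusion of balls, $x_{j+1}\lesssim x_j$. The monotonicity formula gives $\delta_j^2\lesssim W(r_{j-3})-W(r_{j-2})$. For $\zeta\in C^1_c(B^{n+1}_1)$, stationarity gives
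$$r\frac{\mathrm d}{\mathrm dr}\int\zeta\ext\|V_r\|=-\int D\zeta\cdot X^\perp\ext\|V_r\|.$$
Hence
\begin{equation}\label{E:drift}
d(V_r,V_{Rr_j})\lesssim\delta_j\qquad\text{for }Rr_{j+1}\leq r\leq Rr_j.
\end{equation}

Call $j$ \emph{admissible} if Theorem \ref{thm:loj} applies to $V_{r_j}$. Put $\Phi_j:=W(r_{j-3})+c_0\E_j^2$, with $c_0=c_0(n)$ small. For admissible $j$, \eqref{E:L2} gives $\E_{j+1}^2\leq\frac12\E_j^2+C\delta_j^2$. Together with \eqref{E:L1}, this yields
$$\Phi_j-\Phi_{j+1}\gtrsim x_j^2,\qquad\Phi_{j+3}\lesssim x_j^{1+\beta}.$$
Let $y_k:=\Phi_{3k}$ and $s:=\beta/(1+\beta)$. We may assume $y_0\leq1$. Suppose all $j\leq3k+2$ are admissible. Then
\begin{equation}\label{E:rec}
y_{k+1}^{1-s}\lesssim x_{3k}\lesssim\sqrt{y_k-y_{k+1}},\qquad\text{and hence}\qquad x_{3k}\lesssim y_k^s-y_{k+1}^s.
\end{equation}
To see the last step, suppose first that $y_{k+1}>y_k/2$. Then $y_k^s-y_{k+1}^s\gtrsim(y_k-y_{k+1})y_{k+1}^{s-1}\gtrsim\sqrt{y_k-y_{k+1}}$. Otherwise $y_k^s-y_{k+1}^s\gtrsim y_k^s\geq\sqrt{y_k}$.

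Summing \eqref{E:rec} gives $\sum_{j\leq3k+5}x_j\lesssim y_0^s$, and $y_0\to0$ as $\eps\to0$. So for small $\eps=\eps(n)$, \eqref{E:drift} shows that all $j\leq3k+5$ are admissible. The indices $0,1,2$ are admissible for small $\eps$, so by induction every $j$ is.

The first part of \eqref{E:rec} now says $y_{k+1}^{2/(1+\beta)}\lesssim y_k-y_{k+1}$ for all $k$. This implies $y_k\lesssim k^{-(1+\beta)/(1-\beta)}$. Therefore $\sum_{j\geq3k}x_j\lesssim k^{-\beta/(1-\beta)}$. By \eqref{E:drift}, $\|V_r\|$ converges as $r\to0$. An integral varifold is determined by its weight measure, so the tangent cone $\BC_Z$ is unique, and
\begin{equation}\label{E:rate}
d(V_r,\BC_Z)\lesssim|\log r|^{-\beta/(1-\beta)}\qquad\text{for }r\leq1/2.
\end{equation}

Since $W(r_j)\to0$, we have $\Theta_V(Z)=2$. Since $\E_j\to0$, almost every tangent hyperplane of $\BC_Z$ is one of two fixed hyperplanes. On a cone $X\in T_X$ almost everywhere, so $\BC_Z$ is supported in their union. By the constancy theorem and the balancing condition along the axis, each hyperplane has constant integer multiplicity. This proves (i).

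If $d(V',V'')\leq t$ for stationary integral varifolds $V',V''$, then the lower density bound shows that each point of $\spt\|V'\|\cap B^{n+1}_{1/2}$ is within $Ct^{1/(n+1)}$ of $\spt\|V''\|$, provided $t$ is small. So \eqref{E:rate} gives (ii), with $\alpha=\beta/((1-\beta)(n+1))$. Comparing $\BC_Z$ and $\BC_{Z'}$ with $V$ at scale $|Z-Z'|^{1/2}$ gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For (i), a suitable rescaling of $V$ about $Z$ satisfies the hypotheses of Theorem \ref{thm:A}.

For (ii), the cone over the given varifold is stationary in $\R^{n+1}$ and satisfies the hypotheses of Theorem \ref{thm:A}. If the mass is at least $2\mathcal H^{n-1}(S^{n-1})$, the vertex has density at least $2$. A cone is its own tangent cone at the vertex, so it is a sum of two hyperplanes.
\end{proof}

\begin{thebibliography}{DHLS26}

\bibitem[All72]{All} W.~K.~Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

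\bibitem[Alm00]{Alm} F.~J.~Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem[BMW25]{BMW} S.~Becker-Kahn, P.~Minter and N.~Wickramasekera, \emph{On the nature of stationary integral varifolds near multiplicity 2 planes}, arXiv:2507.13148.

\bibitem[BDD25]{BDD} C.~Brena, S.~Decio and C.~De~Lellis, \emph{Remarks and conjectures on stationary varifolds}, arXiv:2503.00651.

\bibitem[DHLS26]{DHLS} C.~De~Lellis, J.~Hirsch, Z.~Lihn and L.~Spolaor, \emph{Stationary varifolds with singularities II}, arXiv:2609.20647.

\bibitem[DS11]{DS} C.~De~Lellis and E.~Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011).

\bibitem[Geh73]{Geh} F.~W.~Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. 130 (1973), 265--277.

\bibitem[Kap17]{Kap} N.~Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. 106 (2017), 393--449.

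\bibitem[KM19]{KM} N.~Kapouleas and P.~McGrath, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, II}, Comm. Pure Appl. Math. 72 (2019), 2121--2195.

\bibitem[KS80]{KS} D.~Kinderlehrer and G.~Stampacchia, \emph{An introduction to variational inequalities and their applications}, Academic Press, 1980.

\bibitem[KMW26]{KMW} B.~Krummel, P.~Minter and N.~Wickramasekera, \emph{A branch set stratification for stationary varifolds with epsilon-regularity}, arXiv:2606.01511.

\bibitem[Men10]{Men} U.~Menne, \emph{A Sobolev Poincar\'e type inequality for integral varifolds}, Calc. Var. Partial Differential Equations 38 (2010), 369--408.

\bibitem[Min24]{Min} P.~Minter, \emph{The structure of stable codimension one integral varifolds near classical cones of density $Q+1/2$}, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem[MW24]{MW} P.~Minter and N.~Wickramasekera, \emph{A structure theory for stable codimension 1 integral varifolds with applications to area minimising hypersurfaces mod $p$}, J. Amer. Math. Soc. 37 (2024), 861--927.

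\bibitem[Ope26a]{OA1} OpenAI, \emph{Almost-everywhere regularity of stationary integral varifolds}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ope26b]{OA2} OpenAI, \emph{A codimension-one bound for the singular set of a stationary integral varifold}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem[SS81]{SS} R.~Schoen and L.~Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

\bibitem[Sim83a]{Sim83} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.

\bibitem[Sim83b]{SimGMT} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[Sim93]{Sim93} L.~Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.

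\bibitem[TT12]{TT} H.~Tavares and S.~Terracini, \emph{Regularity of the nodal set of segregated critical configurations under a weak reflection law}, Calc. Var. Partial Differential Equations 45 (2012), 273--317.

\bibitem[Wei99]{Wei} G.~S.~Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999), 23--50.

\bibitem[Wic14]{Wic} N.~Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014), 843--1007.

\end{thebibliography}

\end{document}
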